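\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{blankcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tc}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lcm}{lcm}

\title{Smooth limits of plane curves are planar for a positive proportion of prime degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

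\begin{document}
\maketitle

Let $D\to T$ be a smooth projective family of complex curves over a smooth pointed curve $0\in T$, and suppose that the fibers over $T\setminus 0$ are plane curves of degree $d$. We call $D_0$ a \textit{smooth limit}. All smooth limits are planar exactly when the locus $P_d\subset M_g$ of plane curves of degree $d$ is closed.

\medskip
\noindent\textbf{Question.} \textit{Is $P_d$ closed for infinitely many $d$?}
\medskip

It is classical that $P_d$ is not closed for composite $d$. DeVleming and Stapleton \cite{DS} show that it is also not closed when $d>2$ is a Markov number, that is, an entry of a positive solution of $a^2+b^2+c^2=3abc$. They conjecture that $P_p$ is closed for every other prime $p$, and they prove this for $p=7$. We know of no larger degree for which closedness appears in the literature. Our main result answers the question.

\begin{maintheorem}\label{thmA}
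The primes $p$ such that every smooth limit of plane curves of degree $p$ is a plane curve have positive lower density among all primes.
\end{maintheorem}

The proof shows that a non-planar limit forces $p$ into one of an explicit list of residue classes with square moduli. Markov triples may be written in any order.

\begin{maintheorem}\label{thmB}
Let $p\ge5$ be a prime for which there is a non-planar smooth limit. Then one of the following holds, with $2bm\le p$ in cases (2)--(4).
\begin{enumerate}
\item $p\equiv1\pmod 4$ or $p\equiv 8\pmod 9$.
\item There are a Markov triple $(a,k,c)$, a divisor $b$ of $kc$ and a multiple $m\ge2$ of $a$ such that $bm^2\mid c(kp-bc)$. Here either $m=a\ge kc$, or $am=c^2+jk^2$ for an integer $j\ge2$.
\item There are an odd number $t$ and a pair $(m,b)\in\{(t,1),(t,2),(2t,1)\}$ with $m\ge11$ such that $t^2\mid p^2-3bmp-(m-2)b^2$.
\item $p$ lies in one of the residual classes of Definition~\ref{def:residual}. These have $m\ge350$.
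\end{enumerate}
\end{maintheorem}

For a given $p$ this is a short finite check. Carrying it out for $7<p<200$ gives the following.

\begin{blankcorollary}
$P_p$ is closed for $p=11,23,31,43,47,59,67,103,131,139,167,191$. For these primes, and for those of Theorem~\ref{thmA}, no smooth limit has gonality less than $p-1$.
\end{blankcorollary}

In \S\ref{sec:normal} we start from the stable pair limit used in \cite{DS} and realize $D_0$ as an ample Cartier divisor on a normal degeneration $X_0$ of $\PP^2$. Such surfaces were studied by B\u adescu \cite{Bad} and Manetti \cite{Man}, to whom the ruled structure we use is essentially due. Those with quotient singularities were classified by Hacking and Prokhorov \cite{HP}. Those with rational singularities were classified by Canedo and Urz\'ua \cite{CU} assuming Wahl's conjecture, which has since been proved \cite{BPSS,PS}. We do not use these classifications, because the singularity of our $X_0$ need not be rational.

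In \S\ref{sec:lattice} we attach a diagonal lattice to $X_0$ by Donaldson's theorem, as Stipsicz, Szab\'o and Wahl \cite{SSW} do for rational homology disk smoothings. A local Riemann--Roch inequality shows that many cosets contain a shortest characteristic vector. This is an algebraic counterpart of the cubiquity condition of \cite{GJ,GO}. In \S\ref{sec:cuts} a count in the spirit of Lisca \cite{Lis} produces a unit vector whose norm gives an equation of Markov type. In the simplest case this parallels the theorem of Evans and Smith \cite{ES} on Lagrangian pinwheels. In \S\ref{sec:two} we use this vector to control the interaction between the multiple fibers of the ruling. Theorem~\ref{thmB} is proved in \S\ref{sec:congruences} and Theorem~\ref{thmA} in \S\ref{sec:sieve}.

\medskip
\noindent\textbf{Remark.} One would like to know exactly which $P_p$ are closed, and we do not determine this. The conditions of Theorem~\ref{thmB} are only shown to be necessary. We make no claim about the primes that satisfy one of them, which include all primes $p\equiv1\pmod4$.

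\section{Smooth limits and normal degenerations of the plane}\label{sec:normal}

Here we place the limit curve on a ruled surface. Throughout the paper $p\ge5$ is prime and $D_0$ is a non-planar smooth limit of degree $p$. We shrink $T$ and make finite base changes freely.

\begin{proposition}\label{prop:normal}
There is a flat projective family $X\to T$ with general fiber $\PP^2$ and normal special fiber $X_0$ that contains $D$ as a relatively ample Cartier divisor. Moreover there are a log canonical pair $(Z,\Delta)$ and a birational morphism $Z\to X_0$, which contracts $\Delta$ and is an isomorphism near $D_0$, such that $K_Z+\Delta+D_0$ is ample.
\end{proposition}

\begin{proof}
Let $(\bar X,\bar D)$ be the stable limit of the pairs $(\PP^2,D_t)$, as in \cite[\S2]{DS}. By adjunction the normalization of $\bar D$ is a family of stable curves, so it is $D$. Let $Z$ be the normalization of the component of $\bar X_0$ containing $\bar D_0$, with conductor $\Delta$. Since $(K_Z+\Delta+\bar D_0)\cdot \bar D_0=2g-2$, the different on $D_0$ vanishes. Hence $\bar D_0=D_0$ lies in the smooth locus of $\bar X_0$, and $\bar D=D$ is Cartier.

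We have $H^1(\bar X_0,\Oc)=0$ because $\bar X_0$ is Du Bois \cite{KK}, and $H^1(D_0,\Oc(iD))=0$ for $i\ge1$ because $p^2>2g-2$. By induction $H^1(\bar X_0,\Oc(iD_0))=0$ for $i\ge0$. So the section ring of $D$ commutes with restriction to $\bar X_0$. The quotient of this restriction by the equation of $D_0$ is the normal domain $\bigoplus H^0(D_0,\Oc(iD))$. The restriction is therefore a finitely generated normal domain, and we take $X$ to be the relative Proj of the section ring.
\end{proof}

Let $\pi\colon Y\to X_0$ be the minimal resolution, $U$ a regular neighborhood of the exceptional locus, and $M$ the union of the Milnor fibers. Then $Y=X^\circ\cup U$ and $\PP^2=X^\circ\cup M$ with $D_0\subset X^\circ$. As $M$ misses a plane curve, its intersection form is zero. So if there are $N$ exceptional curves, $Y$ has signature $1-N$. Since $K_Y\cdot D_0=-3p$, the surface $Y$ is birationally ruled and $b_2^+(Y)=1$. Thus the exceptional curves span $D_0^\perp\subset H^2(Y,\QQ)$, and
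\begin{equation}\label{eq:K}
-K_Y\equiv \tfrac3pD_0+\textstyle\sum\alpha_CC,\qquad \alpha_C\ge0,
\end{equation}
with $C$ running over the exceptional curves. By adjunction, $\alpha_C\ge1$ when $p_a(C)>0$.

\begin{proposition}\label{prop:ruling}
The surface $X_0$ has exactly one singular point $P$. There is a ruling of $Y$, with fiber class $f$, whose only horizontal exceptional curve is a section $B$. Each reducible fiber has exactly one non-exceptional component $G_i$, which is its only $(-1)$-curve and meets just one other component. If $e_i$ is the multiplicity of $G_i$ and $e=D_0\cdot f$, then $e=\lcm(e_i)$ and $2\le e\le p/2$.
\end{proposition}

\begin{proof}
If $Y$ is irrational, take the Albanese ruling. Some exceptional curve is horizontal, since $f$ is not proportional to $D_0$. Intersecting \eqref{eq:K} with $f$ shows that it is unique, that it is a section, and that $3e\le p$.

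Suppose $Y$ is rational. As $D_0$ is not planar, $Y$ maps to some $\mathbb F_k$. Semicontinuity gives $h^0(-K_Y)=h^0(-K_{X_0})\ge10$, so $k\ge4$. The strict transform $B$ of the negative section has $K_Y\cdot B>0$, so it is exceptional by \eqref{eq:K}. The anticanonical sections vanishing twice along $B$ have codimension at most $3$. Hence $-K_Y-2B-6f$ is equivalent to an effective vertical divisor. It follows that no other horizontal curve is exceptional, and that $6e\le3p$.

Since $b_2(Y)=N+1$, each fiber has exactly one non-exceptional component. In a reducible fiber it must be the only $(-1)$-curve. Let $H$ be the Weil divisor class on $X_0$ obtained from $\Oc(1)$, so that $pH\sim D_0$ and $-3H\sim K_{X_0}$. The generic fiber of $Y\setminus B$ is an affine line, so $H$ is equivalent to a vertical divisor. Thus $e/\lcm(e_i)$ divides $H\cdot D_0=p$, and $e=\lcm(e_i)$.

If $G_i$ met two other components, then the chain that it separates from $B$ would contract to a second singular point. There both $pH$ and $e_iH$ are Cartier, so $K_{X_0}$ is Cartier and the point is Du Val. This is impossible, because the form on $M$ is zero. Finally, $0<(K_Z+\Delta+D_0)\cdot f\le e-1$.
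\end{proof}

\section{The lattice of a smooth limit}\label{sec:lattice}

We now extract from $Y$ the combinatorial data on which the rest of the proof depends.

A reducible fiber arises from a smooth one, called curve $0$, by blowing up points $1,\dots,r$ away from $B$, each on the exceptional curve of its predecessor. Write $l\to k$ if point $l$ lies on the strict transform of curve $k$, and call $l$ \textit{free} if there is only one such $k$. By Proposition~\ref{prop:ruling}, $2\to0$ and $r$ is free. We call any such sequence a \textit{fiber}. Put $\tau_r=1$ and $\tau_k=\sum_{l\to k}\tau_l$. The \textit{multiplicity} of the fiber is $\tau_0$.

As for any plane branch, $(\tau_1,\dots,\tau_r)$ is a concatenation of \textit{blocks}. A block of type $(n,q,\ell)$, with $0<q<n$ coprime, begins with a \textit{run}: the sides of the squares in the Euclidean subdivision of an $n\times q$ rectangle. The run is followed by $\ell\ge0$ ones, and the whole block is multiplied by the product of the numbers $n$ of the later blocks. The block has $\ell+1$ free points, and the last block has $\ell\ge1$.

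In a lattice with orthonormal basis $E_1,\dots,E_r$ define the \textit{vertices} and the vector $\xi$ by
\[
v_0=-\sum_{l\to0}E_l,\qquad v_k=E_k-\sum_{l\to k}E_l\quad(0<k<r),\qquad \xi=\sum_{k\ge1}\frac{\tau_k}{\tau_0}E_k .
\]
The vertices are a basis of $\{z\in\ZZ^r:\ip z\xi\in\ZZ\}$, and this lattice has no unit vector. They form a tree with \textit{root} $v_0$, in which adjacent vertices have product $-1$ and other pairs have product $0$. We write $v^*$ for the dual basis, so that $\xi=-v_0^*$. The \textit{norm} of $z$ is $|z|^2$.

Given a nonempty finite set of fibers, form the orthogonal sum of their spaces and add one more unit vector $E_*$. Let $\Lambda$ be the $\ZZ$-span of all the vertices, and put
\[
x(z)=\ip z{E_*},\qquad \kappa=3E_*+\sum E_k,\qquad \chi(z)=\tfrac12\ip z{z+\kappa}.
\]

\begin{definition}
A \textit{system} is a set of fibers together with a full rank lattice $\Gamma$ in this rational vector space such that:
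\begin{enumerate}
\item[(S1)] $\Gamma$ has an orthonormal basis, and $\kappa$ is a characteristic vector of $\Gamma$;
\item[(S2)] $\Gamma\cap\bigoplus\ZZ E_k=\Lambda$;
\item[(S3)] if $z\in\Gamma\setminus\Lambda$ and $-3<x(z)\le0$, then $\chi$ takes the value $-1$ on $z+\Lambda$.
\end{enumerate}
\end{definition}

Since $|\kappa+2z|^2=\operatorname{rank}\Gamma+8+8\chi(z)$, condition (S1) gives $\chi\ge-1$ on $\Gamma$.

\begin{theorem}\label{thm:system}
The reducible fibers of $Y$ carry a system that contains $B=(p/e)E_*+\sum_i\xi_i$.
\end{theorem}

\begin{proof}
Identify $H^2(U,\QQ)$ with $D_0^\perp$, equipped with minus the intersection form. Let $E_k$ be the total transform of the $k$th exceptional curve minus $(\tau_k/\tau_0)f$, and let $E_*=D_0/p-(p/e)f$. These classes are an orthonormal basis. The vertical exceptional curves are the vertices, $B$ has the stated coordinates, and $K_Y+2B$ restricts to $\kappa$.

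Let $\Gamma$ consist of the classes in $H^2(U,\ZZ)$ whose restriction to $\partial U=\partial M$ extends over $M$. As the form on $M$ is zero, $\Gamma$ is the intersection lattice of the closed definite manifold $U\cup-M$. It is diagonal by Donaldson's theorem \cite{Don}. The canonical spin$^c$ structures of $U$ and $M$ agree on the boundary, so $\kappa$ is characteristic. This is (S1).

Let $z\in\Gamma\cap\bigoplus\ZZ E_k$. Since $\ip zB\in\ZZ$, the class $z$ is an integral vertical divisor on $Y$. By Mayer--Vietoris its restriction to $X^\circ$ extends to $\PP^2$. The extension has degree $0$, so it vanishes. Hence $z$ is an integral combination of exceptional curves, which proves (S2).

Now let $z$ be as in (S3). The restriction of $-B-z$ to $\partial M$ is torsion. Its extension to $M$ is also torsion, because the form on $M$ is zero. So the extension is the Chern class of a character of $H_1(M)$, which is a finite group by \cite{GS}. After a base change the monodromy fixes this character, and it extends to the link of $(X,P)$. The corresponding cyclic cover yields a $\QQ$-Cartier divisorial sheaf $\Fc$ on an \'etale neighborhood of $P\in X$, with the given Chern class on $\partial M$.

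Let $U\to U'$ contract the vertical curves. The resulting singularities are rational. So for a divisorial sheaf $\Gc$ on $U'$, the pullback modulo torsion is a line bundle $\tilde\Gc$ that is nef on the vertices, has direct image $\Gc$, and has no higher direct image. If $\tilde\Gc$ has class $-\theta$ with $x(\theta)\le0$ and $\theta\notin\Lambda$, then
\[
\tilde\Gc\cdot B=\frac pe\,x(\theta)-\sum_v\ip\theta v\ip{v^*}{v_0^*}<0,
\]
where $v_0$ is the root of the fiber of $v$. In that case $\Gc/\Gc(-B)\subset\tilde\Gc|_B$ has no sections.

Choose $\Gc$ extending $\Fc|_{X_0\setminus P}$ so that $\tilde\Gc$ has class $L=-B-z'$ with $z'\in z+\Lambda$. The previous paragraph applies to $\Gc(iB)$ and to $\mathcal Hom(\Gc,\omega)(iB)$ for every $i\ge1$. The first case shows that $\pi_*\tilde\Gc$ is reflexive. By local duality, the second shows that $R^1\pi_*\tilde\Gc=0$.

Compactify the \'etale neighborhood to a projective family $X'\to T$ whose total space is smooth away from $P$, and extend $\Fc$ to it. Let $Y'\to X'_0$ resolve the point $P$ only, and glue $\tilde\Gc$ to $\Fc$ on $Y'$. For divisible $i$ we have $\chi(Y',i\pi^*\Fc)=\chi(X'_t,\Fc^{i})-p_g(P)$. Both sides are polynomials in $i$, so the identity holds formally at $i=1$. Riemann--Roch and flatness now give
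\[
\chi(Y',\tilde\Gc)=\chi(X'_0,\Fc|_{X'_0})-p_g(P)+\tfrac12L\cdot(L-K_Y).
\]
The sheaf $\Fc|_{X'_0}$ is contained in $\pi_*\tilde\Gc$ with finite colength, so $\frac12L\cdot(L-K_Y)\ge p_g(P)$. Since $\chi(\Oc_{X_0})=1$, the number $p_g(P)$ is the genus $g(B)$. By adjunction $\frac12L\cdot(L-K_Y)=g(B)-1-\chi(z')$. Thus $\chi(z')\le-1$, which is (S3).
\end{proof}

Deleting the first few blocks of a fiber leaves a fiber. A \textit{truncation} deletes some initial blocks, possibly all of them, from each fiber.

\begin{lemma}\label{lem:truncate}
Let $I$ be the $\ZZ$-span of the deleted $E_k$. Then $\Gamma'=(\Gamma+I)\cap I^\perp$ is a system on the remaining fibers.
\end{lemma}

\begin{proof}
The dual of $\Gamma'$ is the projection of $\Gamma\cap(I+I^\perp)$, which is $\Gamma'$. So $\Gamma'$ is unimodular, and the projection of $\kappa$ is characteristic. In each fiber, the subset sums of the deleted $\tau_k$ include every multiple of the last of them up to $\tau_0$. Hence any $z'\in\Gamma'$ has a lift $z\in\Gamma$ whose deleted coordinates lie in $\{0,-1\}$, and then $\chi(z')=\chi(z)\ge-1$. By Elkies \cite{Elk}, a definite unimodular lattice with no characteristic vector of norm less than its rank is diagonal. This gives (S1). Conditions (S2) and (S3) follow by lifting and projecting, since $\chi\ge0$ on $I$ and $\Lambda$ projects onto the span of the new vertices.
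\end{proof}

Call a fiber \textit{regular} at a prime $q$ if $q\mid\tau_0$ and $q\nmid\sum_{k\ge1}\tau_k^2$.

\begin{lemma}\label{lem:regular}
For each fiber of a system there is $B_i\in\Gamma$ congruent to $x(B_i)E_*+\xi_i$ modulo $\bigoplus\ZZ E_k$. If the fiber is regular at $q$, then $x(B_i)$ and $1/\tau_0$ have the same $q$-adic valuation. At most one fiber is regular at $q$. In the system of Theorem~\ref{thm:system}, for each prime $q\mid e$ some fiber with $q\nmid e/e_i$ is regular at $q$.
\end{lemma}

\begin{proof}
Dualizing (S2) shows that $\Lambda^\vee$ is the sum of $\bigoplus\ZZ E_k$ and the projection of $\Gamma$. This gives $B_i$. The other three claims follow from the integrality of $|B_i|^2$, of $\ip{B_i}{B_j}$ and of $|B|^2$ respectively.
\end{proof}

\section{Unit vectors and the Markov equation}\label{sec:cuts}

A fiber is \textit{Wahl} if it is a single block $(n,q,1)$. It is \textit{nodal} if it is a single block $(n,q,\ell)$ with $\ell\ge2$, or consists of two blocks $(n,q,\ell)$ and $(a,q',1)$. Every fiber that is not Wahl truncates to a nodal one. \textit{In this section and the next, all fibers are Wahl or nodal.} Our aim is to find a unit vector of a special shape.

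\subsection{The equations of a cut}
Put $a=1$ for a single block, so that the multiplicity is always $m=na$. Let $j=\sum\tau_k^2$ and $\Theta=\sum\tau_k/a$, both summed over the points after the first run. Then $j=\ell$ if $a=1$, and $j=a^2\ell+aq'+1$ otherwise. In both cases $\Theta=1+(j-1)/a^2$.

Let $F$ be the vertex of the last point of the first run. The earlier vertices form two chains of determinant $n$ attached to $F$: a chain $R$ containing the root, and a chain $S$. In a nodal fiber the later vertices form a third chain $Q$. Denote the neighbors of $F$ by $F_R,F_S,F_Q$.

For $v\in R\cup S$, let $\Delta_v$ be the determinant of the chain strictly between $v$ and $F$, and let $\mu_v$ be the determinant of the chain strictly on the other side of $v$. Put $\Delta_F=0$ and $\mu_F=n$. We have $F^*=-\sum(\tau_k/a)E_k$, summed after the first run, and $v^*-(\mu_v/n)F^*$ is the dual of $v$ in its own chain. Inverting the matrix of a chain gives
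\begin{equation}\label{eq:dual}
\ip{v^*}{v'^*}=\frac{\mu_v\Delta_{v'}}n+\frac{\mu_v\mu_{v'}j}{m^2},\qquad
-\ip\kappa{v^*}=1+\frac{\mu_v(\Theta-1)\pm\Delta_v}n .
\end{equation}
Here $v'$ lies on the path from $v$ to $F$, and the upper sign is taken on $R$. For $v\in R$ and $v'\in S$ the term $\mu_v\Delta_{v'}/n$ is omitted.

We write $\eps\equiv\sum c_vv^*$ to mean that $\ip\eps v=c_v$ for every vertex of the system. The \textit{support} of $\eps$ is the set of $v$ with $c_v\ne0$.

\begin{definition}
A \textit{cut} is a unit vector $\eps\in\Gamma$ with $\ip\kappa\eps=1$ of one of the following kinds:
\begin{itemize}
\item an \textit{edge cut}, $\eps\equiv v^*-v'^*$ with $v'$ a child of $v$;
\item a \textit{node cut}, $\eps\equiv F^*-F_S^*-F_Q^*$;
\item a \textit{reversed cut}, $\eps\equiv-F^*+F_S^*+F_Q^*$.
\end{itemize}
\end{definition}

For an edge cut on $R\cup F$ (upper sign) or on $F\cup S$ (lower sign), put $K=|\mu_v-\mu_{v'}|$, $y=|\Delta_v-\Delta_{v'}|$ and $\sigma=mx(\eps)$. The identity $|\mu_{v'}\Delta_v-\mu_v\Delta_{v'}|=n$ gives $n\ge Ky$. By \eqref{eq:dual}, the conditions $|\eps|^2=\ip\kappa\eps=1$ become
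\begin{equation}\label{eq:cut}
\sigma^2=K(a^2yn-Kj),\qquad 3a\sigma=a^2(n+y)\mp K(j-1),
\end{equation}
and we have
\begin{equation}\label{eq:xi}
-m^2\ip\eps\xi=\sigma^2/K\ \text{ (upper sign)},\qquad -m^2\ip\eps\xi=Kj\ \text{ (lower sign)}.
\end{equation}
For a node cut put $i=|F|^2-1$. Then $\eps-F\equiv F_R^*-iF^*$ has norm $i$ and pairs with $\kappa$ to $i$. The same formulas follow, with the upper sign, $y=1$ and $K=in-\mu_{F_R}$.

On an edge of $F\cup Q$ there are two possibilities. Either $v^*-v'^*=-E_k$, and then (S2) excludes a cut. Or the edge belongs to the Wahl fiber formed by the second block, and a cut on it is also a cut of that truncation.

We call a cut \textit{Markov} if it lies on a Wahl fiber, or on an edge of $F\cup Q$, or has the upper sign and $y=1$.

\begin{lemma}\label{lem:markov}
Let $\eps$ be a Markov cut. If it lies on an edge of $F\cup Q$, first delete the first block. Then there is a Markov triple $(a,k,c)$ with $x(\eps)=kc/m$ and $\ip\eps\xi=-c^2/m^2$. Here $m=a\ge kc$ if the fiber is Wahl, and otherwise $a$ is as above and $am=c^2+jk^2$. Moreover, if $\ell\le2$ then every edge or node cut has $x(\eps)\ne0$.
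\end{lemma}

\begin{proof}
The positive integer solutions of $(X+Y+Z)^2=9XYZ$ are the squares of Markov triples. Indeed, the mutation $Z\mapsto(X+Y)^2/Z$ preserves triples of squares and reduces any solution to one with $X\le Y\le Z\le X+Y$. For such a solution $9XY\le(X+2Y)^2/Y\le9Y$, which forces $(1,1,1)$.

Put $C=a^2yn-Kj=\sigma^2/K$. For a Wahl fiber, \eqref{eq:cut} gives $3n\sigma=K+C+n^2$. For the upper sign and $y=1$ it gives $3a\sigma=K+C+a^2$. So $K=k^2$, $C=c^2$ and $\sigma=kc$. Now apply \eqref{eq:xi}, exchanging $k$ and $c$ in the case of the lower sign.

For the last claim, $\sigma>0$ in the case of the lower sign. For the upper sign and $y\ge2$ we have $a^2yn\ge4a^2K>Kj$.
\end{proof}

\subsection{States and pivots}
On $\Lambda$ we have $\chi(\sum z_kE_k)=\sum\binom{z_k+1}2\ge0$. In terms of vertices,
\begin{equation}\label{eq:chi}
\chi\Big(\sum n_vv\Big)=\sum_{v'\text{ child of }v}\binom{n_{v'}-n_v+1}2+\sum_v\big(|v|^2-\operatorname{val}v\big)\binom{n_v}2,
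\end{equation}
where $\operatorname{val}$ is the valence. A \textit{state} is an element $z\in\Lambda$ with $\chi(z)=0$, that is, with all $z_k\in\{0,-1\}$. It is a sum of states of the separate fibers. The sum of a set of vertices that is closed under taking parents is a state, which we call \textit{rooted}.

The coefficients $n_v$ of any state are nonnegative, because $\chi(z^+-z^-)\ge\chi(z^+)+\chi(-z^-)$ and $\ip\kappa v\le0$ for all $v$. Each connected component of a state is a state, and its root coefficient $-\ip z\xi$ is positive. So the vertices with $n_v>0$ form a rooted state. In a Wahl fiber, and in a nodal fiber with $\ell=0$, all terms of \eqref{eq:chi} are nonnegative and every state is rooted.

For a state $z$, the characteristic vector $\kappa_z=\kappa+2z$ has norm $\operatorname{rank}\Gamma+8$. Hence there is an orthonormal basis with $\kappa_z=3\eps_0+\sum_{i\ge1}\eps_i$. We call $\eps_0$ the \textit{pivot} of $z$. For $y=\sum y_i\eps_i$ we have
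\begin{equation}\label{eq:cost}
\chi(z+y)=\binom{y_0+2}2-1+\sum_{i\ge1}\binom{y_i+1}2,
\end{equation}
and we call the last sum the \textit{cost} of $y$ at $z$.

Let $z$ be rooted. Then $\chi(z+v)\le1$ for $v\notin z$, while for $v\in z$ the number $\chi(z-v)$ counts the children of $v$ in $z$. So \eqref{eq:cost} gives the \textit{sign rule}: $\ip{\eps_0}v\le0$ for $v\notin z$, and $\ip{\eps_0}v\ge0$ for $v\in z$ unless $v$ has two children in $z$. Likewise, at the state $0$ each vertex has cost at most $2$ and each state has cost at most $1$.

The next lemma is our only use of (S3).

\begin{lemma}\label{lem:pivot}
For every unit vector $\eps\in\Gamma$, one of $\pm\eps$ is the pivot of a state.
\end{lemma}

\begin{proof}
We may assume $x(\eps)\ge0$. By (S3) there is $z\in\Lambda$ with
\[
-1=\chi(z-\eps)=\chi(z)+\tfrac12\big(1-\ip{\kappa+2z}\eps\big).
\]
All coordinates of $\kappa+2z-2\eps$ are then $\pm1$, so $\ip{\kappa+2z}\eps\in\{1,3\}$. As $\chi(z)\ge0$, this pairing is $3$ and $\chi(z)=0$.
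\end{proof}

\subsection{The string through the node}
Fix a nodal fiber with $\ell\ge1$, so that $|F|^2=2$. Its first block ends with $L=s+\ell$ equal entries, of which $s\ge2$ belong to the run. Relabel the corresponding basis vectors $E_1,\dots,E_L$. The vertices $g_i=E_i-E_{i+1}$ form the \textit{string}, and $F=g_s$. At most three other vertices involve these vectors:
\begin{itemize}
\item $u\in\{F_R,F_S\}$, which contains $-E_1-\dots-E_s$;
\item $u'$, which contains $-E_1$ and is absent exactly when $u$ is the root;
\item $u''$, which contains $E_L$ and is absent exactly when $a=1$.
\end{itemize}
Each of the three has norm at least $3$ unless it is the root.

There are orthonormal $f_1,\dots,f_L\in\Gamma$ with $g_i=f_i-f_{i+1}$. The only other embedding of a root system of type $A$ in a diagonal lattice would make $(g_1+g_3)/2$ a unit vector orthogonal to $\kappa$, which is impossible. So $f_i=E_i+\omega$ for a single vector $\omega$, which is nonzero by (S2). The pairing $\eta=\ip\kappa{f_i}$ is independent of $i$, hence equal to $\pm1$. Put $\psi(v)=\ip\omega v$, which vanishes on the string. From $|f_L|^2=1$ we obtain
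\begin{equation}\label{eq:omega}
0<|\omega|^2=-2\ip\omega{E_L}=\frac2n\sum_{v\in R\cup S}\psi(v)\mu_v .
\end{equation}
A vertex $v\ne u$ of the system \textit{covers} the string if $\psi(v)\ne0$. Such a vertex has norm at least $L-1$.

Suppose that $\psi$ is nonzero at just one vertex $v$. Then $v\in R\cup S$ by \eqref{eq:omega}, and $|\omega|^2>\psi(v)^2\mu_v\Delta_v/n$ by \eqref{eq:dual}. So $\psi(v)=\Delta_v=1$, which means that $\omega\equiv u^*$.

\begin{lemma}\label{lem:deep}
Suppose that $\ell\ge3$, or that $\ell=2$ and $a>1$. If $\eta=-1$, the string is not covered. If $\eta=1$, then $\ell=2$ and $\psi(u)=1$.
\end{lemma}

\begin{proof}
We compute costs at the state $0$. A vertex $v\ne u$ outside the string has at least three coordinates equal to $\eta\psi(v)$, so $\eta\psi(v)\in\{0,-1\}$. The vertex $u$ has $s$ coordinates equal to $\eta(\psi(u)-1)$ and $\ell$ equal to $\eta\psi(u)$.

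If $\eta=1$, then \eqref{eq:omega} forces $\psi(u)\ge1$, and the bound on the cost of $u$ gives the claim. If $\eta=-1$, the same bound gives $\psi(u)\ge0$. The sum of all vertices is a state, and at least two of its coordinates equal $-\sum\psi(v)$. So $\sum\psi(v)\le1$, and $\psi$ is nonzero at just one vertex.
\end{proof}

\begin{lemma}\label{lem:uncovered}
If the string is not covered, then $u=F_S$. Moreover, either $\eta=-1$ and $-f_s$ is a Markov cut, or $\eta=1$, $\ell\le2$ and $f_{s+1}$ is a reversed cut with $x(f_{s+1})>0$.
\end{lemma}

\begin{proof}
We have $\omega\equiv u^*$, so $f_s\equiv F^*-g_{s-1}^*$ and $f_{s+1}\equiv u^*-F^*+F_Q^*$. If $\eta=1$, then $3x(\omega)=-\ip\kappa{u^*}>0$. It therefore suffices to exclude $u=F_R$. If $\eta=1$ in that case, then $f_{s+1}$ is the pivot of the path from the root to $u$, and $F_Q$ violates the sign rule.

So let $u=F_R$ and $\eta=-1$. Take a state $z=\sum n_vv=\sum z_kE_k$ with pivot $\pm f_L$. We have $\ip{\kappa_z}{f_i}=2(z_i+n_u)-1$. If $n_u=0$ then $z_L=0$, so the pivot cannot be $-f_L$. Since the pivot is unique, it follows that $n_u=2$, $z_L=0$ and $z_i=-1$ for $i<L$. Hence $n_F=s+n_{u'}$. On the other hand,
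\[
n_F=\ip z{F^*}\le\Theta-1<j/a^2\le n/\mu_u\le s+1,
\]
where $j/a^2\le n/\mu_u$ expresses $|u^*|^2\le|\omega|^2$. If $u$ is the root, then $n/\mu_u=s$ and we have a contradiction.

Otherwise $n_{u'}=0$, so the coefficients of $z$ vanish on $S$ from $u'$ onward. Each point of the run lies on one earlier curve of $R$ and on at most one of $S$. For the point of a vertex of $R$, the former curve is its parent. So $z_k\le0$ shows that $n_v\ge n_u=2$ throughout $R$. But then the coordinate of $z$ at the point of $u'$ is at most $-2$, a contradiction.
\end{proof}

If the string is covered, then $\ell\le2$ by Lemma~\ref{lem:deep}. In that case let $\Tc$ be the string together with the root, if it has norm $2$ and is adjacent to the string, and with $u$, if $a>1$, $\ell=2$ and $|u|^2=3$.

In the last case Lemma~\ref{lem:deep} and \eqref{eq:cost} give $u=f_{s+1}+f_{s+2}-\eps_0$, where $\eps_0$ is the pivot of $0$. By the sign rule, a second neighbor of $u$ then covers the string, so it has norm at least $4$.

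\begin{lemma}\label{lem:states}
If the string is covered, every state has $n_v\le1$ for all $v\notin\Tc$ in this fiber. If $\ell=1$, every state has $n_F-n_{F_S}\in\{0,1\}$.
\end{lemma}

\begin{proof}
We have $n_F=\ip z{F^*}\le\Theta$. So $n_F\le2$, except that $n_F=3$ may occur when $a>1$ and $\ell=2$. In that case $u$ has cost $2$ and is not the root. If $n_F\le1$, the state is rooted.

Otherwise the only negative term of \eqref{eq:chi} is $-\binom{n_F}2$. The root and the edges of $R\cup F$ contribute at least $n_F-1$. If $n_F=3$, then at least one more unit comes from the vertex $u$ (if $n_u\ge2$) or from the edge $uF$ (if $n_u\le1$). All these estimates must therefore be equalities. So $n_v$ does not decrease from the root to $F$, and it does not increase beyond $F$. No vertex of norm at least $3$ has $n_v\ge2$, except possibly $u$ when $n_F=3$ and $|u|^2=3$. When $n_F=2$, each drop is at most $1$.
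\end{proof}

\begin{lemma}\label{lem:backward}
Let $v$ be a vertex with parent $v_-$. There is no unit vector $\eps\in\Gamma$ with $\ip\kappa\eps=1$ of either of the following kinds:
\begin{enumerate}
\item $\eps\equiv v^*-v_-^*-v_+^*$ for a child $v_+$, where $v=F$ or all states of the fiber are rooted;
\item $\eps\equiv v^*-v_-^*$ with $v\ne F$, in a nodal fiber that has $\ell=0$ or a covered string.
\end{enumerate}
\end{lemma}

\begin{proof}
Such an $\eps$ pairs to $0$ or $-1$ with every rooted state. This contradicts Lemma~\ref{lem:pivot} unless some state has a coefficient at least $2$ on the support of $\eps$. So we may assume that the fiber is nodal with $\ell\ge1$.

(1) If $v_+=F_S$, then $\eps=E_s$, against (S2). Let $v_+=F_Q$. If $\ell\ge2$, then $\eps=-f_{s+1}$, the string is not covered and $u=F_R$, against Lemma~\ref{lem:uncovered}. If $\ell=1$, the unit vector $\eps-F\equiv F_S^*-F^*$ contradicts Lemmas~\ref{lem:pivot} and~\ref{lem:states}.

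(2) The edge $v_-v$ meets $\Tc$. When $u\in\Tc$ has norm $3$, none of its three coordinate vectors has this shape. So the edge meets the string, and $\eps=\pm f_i$. Comparing supports shows that no vertex covers the string, unless $\ell=1$, $i=L$ and the edge joins $F$ to $u$. In that case $v=F_S$, and we conclude as in (1).
\end{proof}

\subsection{Existence of a cut}

\begin{proposition}\label{prop:cut}
There is a cut $\eps$ with $x(\eps)\ne0$. If every string of the system is covered, it can be chosen to be an edge cut or a node cut.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:uncovered} we may assume that every string is covered. Then $\ell\le2$ in every fiber, so by Lemma~\ref{lem:markov} it suffices to find an edge cut or a node cut. For a unit vector $\eps\equiv\sum c_vv^*$ put
\[
\nu(\eps)=\sum_vc_v^2+\sum_{\text{edges }vv'}c_vc_{v'} .
\]
Suppose the fibers have $r$ points in total, of which $\phi$ are free. The sum of $\nu$ over an orthonormal basis is $\sum|v|^2$ minus the number of edges. This is the number of relations $l\to k$, namely $2r-\phi$. As $\Gamma$ has rank $r+1$,
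\begin{equation}\label{eq:count}
\sum_\eps\big(2-\nu(\eps)\big)=\phi+2 .
\end{equation}

No support is empty, since otherwise $E_*$ would be the pivot of every state, against Lemma~\ref{lem:pivot}. For the pivot of $0$ all $c_v\le0$, and for the other basis vectors $|c_v|\le2$. On a chain $\nu$ is positive definite. On a tree with three arms,
\[
2\nu=\sum_{\text{edges}}(c_v+c_{v'})^2+\sum_{\operatorname{val}v=1}c_v^2-c_F^2\ge3|c_F|-c_F^2 .
\]
So each connected component of the support contributes at least $1$ to $\nu$. By \eqref{eq:count}, at least $\phi+2$ basis vectors have $\nu=1$. We call them \textit{simple}. Their supports are connected, and their signs alternate along edges.

Consider a fiber with a covered string and $\phi'$ free points. We claim that fewer than $\phi'$ simple vectors have support meeting $\Tc$. Fix a covering vertex. If $f_i$ is simple, then $i$ lies in $\{1,2\}$, $\{s,s+1\}$ or $\{L-1,L\}$, according as the path from that vertex enters the string through $u'$, $u$ or $u''$. If that vertex lies in another fiber, no $f_i$ is simple. Each vertex of $\Tc$ outside the string involves at most one further basis vector. When $a>1$ this proves the claim, since $\phi'=3+\ell$. When $a=1$ we have $\phi'=3$. If the root then belongs to $\Tc$, all vertices of the fiber other than $u$ have norm $2$, so the covering vertex lies in another fiber. The claim follows.

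By Lemmas~\ref{lem:pivot} and~\ref{lem:states}, every other simple vector is, up to sign, the pivot $\eps$ of a rooted state $z$. Take $z$ minimal. By the sign rule and the alternation of signs, one of the following holds:
\begin{itemize}
\item $z=0$;
\item $z$ is the path to $F$ together with $F_S$ and $F_Q$, in a fiber with $\ell=0$ and so $\phi'=3$;
\item $z$ is the path to a vertex $v$, and $\eps\equiv v^*-\sum v'^*$ for some set of children $v'$.
\end{itemize}
The first case accounts for one vector, and the second for one vector per fiber. In the third case the set of children is empty at most once, since $\eps\equiv v^*$ is then the pivot of the sum of all vertices. In total we have set aside at most $\phi+1$ simple vectors. Any remaining one is an edge cut or a node cut.
\end{proof}

\section{Comparing two multiple fibers}\label{sec:two}

A cut on one fiber makes the embedding of every other fiber rigid. Fix a cut $\eps$ with $x(\eps)\ne0$. It is the pivot of a rooted state $z$. For an edge cut $z$ is the path to $v$, for a node cut it is the path to $F$, and for a reversed cut it is the path to $F$ together with $F_S$ and $F_Q$. We use the orthonormal basis and the cost determined by $z$.

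For each vertex $v$, let $\bar v$ be its projection to $\eps^\perp$. Since $x(\eps)\ne0$, the $\bar v$ form a rational basis of $\eps^\perp$. Put $y_v=-\bar v$ if $v\in z$, and $y_v=\bar v$ otherwise. By \eqref{eq:cost}, each $y_v$ has cost at most $1$, and two of cost $1$ have nonpositive product. Indeed, a positive product can occur only along an edge leaving $z$ whose outer vertex is orthogonal to $\eps$, and that vertex has cost $0$.

Let $W$ be a fiber other than that of $\eps$, and let $\Cc$ be the set of basis vectors that occur in its vertices. Every rooted state of $W$ has cost $0$, so its coordinates lie in $\{0,-1\}$. Hence each vertex of $W$ other than the root has a single coordinate equal to $1$, its \textit{head}. The coordinates equal to $-1$ are its \textit{tails}, and all others are $0$.

A vertex $v\notin W$ \textit{touches} $W$ if $y_v$ has a nonzero coordinate in $\Cc$. Since $y_v$ is orthogonal to all rooted states of $W$, it then has a head in $\Cc$, and its other coordinates lie in $\{0,-1\}$. In particular, a vector of cost $0$ that is orthogonal to $W$ vanishes on $\Cc$. The heads of the vertices of $W$ and of the touching vertices are all distinct, because their products are nonpositive.

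\begin{proposition}\label{prop:wahl}
The fiber $W$ is Wahl. If it has multiplicity $w$ and $r$ vertices, then there are $r-2$ touching vertices, and their restrictions to $\Cc$ form a chain of determinant $w^2$.
\end{proposition}

\begin{proof}
Suppose the head $h$ of $v\in W$ is a tail both of its parent $v_-$ and of a child $v_+$. Considering rooted states shows that no other vertex of $W$ involves $h$. If a touching vector $y$ had the tail $h$, it would share a tail $h'$ with $v$. The vertices $v$ and $v_+$ share no tail and have product $-1$, so $h'$ is not the head of $v_+$. The path to $v_+$ would then contain two tails of $y$, and would not be orthogonal to $y$. Hence $h\equiv v^*-v_-^*-v_+^*$. By Lemma~\ref{lem:backward}(1), this cannot happen if $v=F$ or if all states of $W$ are rooted.

Suppose $W$ is nodal with $\ell\ge1$, and write $F=h-h'$. Each of its three neighbors has the tail $h$ or the head $h'$. At most one has the head $h'$. The two children cannot both have the tail $h$, again by considering rooted states. So $h$ is a tail of the parent and of a child, which we have just excluded. Thus all states of $W$ are rooted.

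By induction from the root, the head of each vertex is now a tail of its parent. It is not a tail of any other vertex $v'$. Otherwise $v'$ would be a descendant, and orthogonality would force $v'$ to have as tails the heads of all the vertices in between, including its own parent. So $\Cc$ consists of one vector for each edge of $W$, together with \textit{private} tails, each occurring in a single vertex of $W$.

Orthogonality to $W$ now determines the restriction to $\Cc$ of a touching vector. It is an \textit{arrow} $t-(\text{edges of a path})-t'$, where $t,t'$ are private tails and the path, possibly empty, descends from the vertex of $t$ to that of $t'$. At most one arrow starts at each $t$. The arrows span the orthogonal complement of $W$ in $\QQ^{\Cc}$, so they connect all the private tails. But each leaf other than the root has private tails, and no arrow leaves that set. Two such leaves would disconnect the graph of arrows. Hence $W$ is a chain, that is, a Wahl fiber.

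Two arrows cannot overlap or end at the same tail, since their product would be positive. So they form one directed path through all the private tails. They are therefore a $\ZZ$-basis of the orthogonal complement of the primitive sublattice of $\ZZ^{\Cc}$ spanned by $W$, which has determinant $w^2$. Finally $\sum_{v\in W}|v|^2=3r-3$, so there are $r-1$ private tails.
\end{proof}

\begin{proposition}\label{prop:exact}
Suppose a system consists of one nodal fiber, which has no Markov cut, and of Wahl fibers, one of which has multiplicity $w\ge5$. Then $\ell\le2$, and there is an edge cut on $R\cup F$ or $F\cup S$ with $K=w^2$. No other Wahl fiber has multiplicity at least $5$.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:cut} and~\ref{prop:wahl}, the nodal fiber has a cut $\eps$ with $x(\eps)\ne0$. Let $W$ be the fiber of multiplicity $w$. It has at least five vertices, so there are at least three touching vertices. They lie in the nodal fiber, since rooted states of the other fibers have cost $0$.

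The vectors $\bar v$ of the nodal fiber fall into two orthogonal connected \textit{sides}: the near side, which contains the root, and the far side. For a touching vertex $v$, let $v^\circ$ be the part of $\bar v$ outside $\Cc$. By Proposition~\ref{prop:wahl}, the non-touching $\bar v'$ outside $W$ form a basis for the coordinates outside $\Cc\cup\{\eps\}$. So $v^\circ$ is a combination, with negative coefficients, of the non-touching components that are adjacent to $v$ on its own side. Consecutive arrows are not orthogonal, so all the touching vertices lie on one side.

We make the following observation. Suppose that this side lies entirely inside or entirely outside $z$, and that $\ip{\kappa_z}{y_v}\le0$ on it. Then the part of a touching $y_v$ outside $\Cc$ pairs nonnegatively with $\kappa_z$. Its coordinates lie in $\{0,-1\}$, so it is zero. Hence the whole side touches $W$, and it is a chain of determinant $w^2$.

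For a reversed cut, the observation excludes the near side, because $y_F$ has cost $0$. On the far side only $F_S$ and $F_Q$ can touch, because the paths starting at their children have cost $0$. So $\eps$ is not reversed. By Lemma~\ref{lem:uncovered}, either $\ell=0$ or the string is covered. In particular $\ell\le2$, and $\eps\equiv v^*-v'^*$ is an edge cut.

\textit{The far side.} If $|v'|^2=2$, then $v'$ does not touch and $\bar v'$ is a cut further down, with which we replace $\eps$. When this process stops, the observation applies. So the far side is a chain, the cut lies on $F\cup S$, and $K=\mu_v-\mu_{v'}$ is the determinant $w^2$ of that chain.

\textit{The near side.} The touching vertices lie on the path $z$, since paths branching off from $z$ have cost $0$. On $\Cc$, the vector $\kappa=\kappa_z-2z$ is $\kappa_z$ plus twice the sum of all the arrows. So the pivot of $0$ lies in $\Cc$, and $\chi\ge0$ on vectors that vanish on $\Cc$. On the restriction to $\Cc$ of a touching vertex, $\chi$ equals $0$ for the first and last arrows and $1$ for the others. Thus $\chi(v_1^\circ)\le1$ for the two end vertices $v_1$, with $\chi(v_1^\circ)=0$ if $v_1$ is the root or $v$. For the inner ones $\chi(v_1^\circ)=0$.

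On the near side every projected vertex pairs nonpositively with $\kappa$, and the root and $\bar v$ pair negatively. Hence $|v_1^\circ|^2\le2\chi(v_1^\circ)$, with strict inequality if an adjacent non-touching component contains the root or $v$. It follows that $v_1^\circ=0$ for the inner vertices, so the touching vertices form a subpath of $z$. Its top $v_1$ is the root, since otherwise $v_1^\circ$ is a unit vector forbidden by Lemma~\ref{lem:backward}. If its bottom $v_2$ is not $v$, then $v_2^\circ$ is a cut. In either case the touching vertices make up the entire near side of a cut. This cut is not Markov, so it is an edge cut on $R$, and $K$ is the determinant $w^2$ of its near side.

Finally, if there is a cut on $R$, then only the second alternative is possible and the root touches $W$. Otherwise only the first is possible and the leaf of $S$ touches $W$. A vertex has only one head, and different Wahl fibers have disjoint sets $\Cc$. So $W$ is unique.
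\end{proof}

\section{Congruences for the degree}\label{sec:congruences}

We return to the system of Theorem~\ref{thm:system} and prove Theorem~\ref{thmB}. Recall that the entries of a Markov triple are pairwise coprime, that none is divisible by $4$, and that their odd prime factors are $1$ modulo $4$.

\begin{definition}\label{def:residual}
A \textit{residual class} is specified by the following data:
\begin{itemize}
\item Markov numbers $a<w$ with $a\ne2$ and $w\ge5$, and a divisor $b$ of $\lcm(2,w)$;
\item $j=2$ if $a=1$, and otherwise $j=a^2\ell+aq'+1$ with $0\le\ell\le2$, $0<q'<a$ and $q'^2\equiv-9\pmod a$;
\item a sign and an integer solution $(n,y,\sigma)$ of \eqref{eq:cut} with $K=w^2$ and $n\ge Ky>0$, where $y\ge2$ if $a=1$.
\end{itemize}
Put $m=na$ and let $t$ be the largest divisor of $m$ prime to $j$. We require that $t$ be prime to $bw$ and that $m/t$ divide $\lcm(2,w)$. Then $\sigma$ is prime to $t$. The class is given by $\sigma p\equiv b\sigma^2/K\pmod{t^2}$ for the upper sign, and by $\sigma p\equiv bKj\pmod{t^2}$ for the lower sign.
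\end{definition}

For $a=1$ the equations say that $(n+y\mp K)^2-9K(yn-2K)=0$. The left side is negative at $n=Ky$ and at $n=7Ky$. So for each $y$ and each sign there is at most one solution $n$, and $n\ge7w^2y$. For $a\ge5$ we have $m\ge5\cdot13^2$. Thus $m\ge350$ in all cases.

\begin{proof}[Proof of Theorem~\ref{thmB}]
If two fibers were not Wahl, we could truncate to a system of two nodal fibers, contradicting Propositions~\ref{prop:cut} and~\ref{prop:wahl}. So at most one fiber is not Wahl, and we call it the \textit{main} fiber. If all fibers are Wahl, the main fiber is the one of largest multiplicity.

Truncating to a single block $(n,q,1)$ shows that such an $n$ is a Markov number, by Proposition~\ref{prop:cut} and Lemma~\ref{lem:markov}. A fiber ending in that block is regular at every prime factor of $n$. So by Lemma~\ref{lem:regular} these numbers $n$ are pairwise coprime.

Let the main fiber have multiplicity $e_1$, and put $b=e/e_1$. This divides the product of the other multiplicities. Suppose we truncate the main fiber to one of multiplicity $m$ and keep the other fibers. Then $2bm\le p$, and the projection of $(e_1/m)B$ lies in the new lattice. Hence every $\eps$ in that lattice whose support lies in the main fiber satisfies
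\begin{equation}\label{eq:integral}
\frac p{bm}\,x(\eps)+\ip\eps\xi\in\ZZ .
\end{equation}
For a Markov cut this says that $bm^2\mid c(kp-bc)$. In particular $b\mid kc$, and (2) holds.

Suppose first that the last block of the main fiber is $(a,q',1)$. If $a=2$, the other multiplicities are odd, so $b\equiv1\pmod4$. The nonintegral coordinates of $(e/2)B$ are $(p,b,b,b)/2$, and the integrality of $\chi((e/2)B)$ gives $p\equiv b\pmod4$. So (1) holds.

Next suppose $a$ exceeds all the other multiplicities, and truncate the main fiber to this block. Some fiber has a Markov cut $\eps$. Pairing $\eps$ with the vectors $B_i$ of Lemma~\ref{lem:regular} shows that the multiplicities of the remaining fibers divide $kc$. So $\eps$ lies on the fiber of largest multiplicity, and (2) holds.

In all other cases, truncate the main fiber to a nodal one. Either $a=1$, or $a\ge5$ and there is a Wahl fiber of multiplicity $w>a$. We may assume that the nodal fiber has no Markov cut. For the original main fiber $\sum\tau_k^2\equiv j\pmod m$. So by Lemma~\ref{lem:regular}, a prime factor of $m$ divides $j$ exactly when it divides another multiplicity, and then its full power in $m$ divides that multiplicity.

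Suppose some Wahl fiber has multiplicity $w\ge5$. Proposition~\ref{prop:exact} provides a cut with $K=w^2$, and shows that $b\mid\lcm(2,w)$. For $a>1$, reducing \eqref{eq:cut} modulo $a$ gives $q'^2\equiv-9$. For $a=y=1$, the upper sign would give a Markov cut, and with the lower sign \eqref{eq:cut} has no real solution. So \eqref{eq:xi} and \eqref{eq:integral} give (4).

It remains to treat $a=1$ when there is at most one other fiber, of multiplicity $2$. If the string is not covered, Lemma~\ref{lem:uncovered} gives $\ell=2$ and $\eta=1$. With $\mu=\mu_u$ and $\sigma=nx(\omega)$, formulas \eqref{eq:dual} and \eqref{eq:omega} give
\[
\sigma^2=\mu(n-2\mu),\qquad 3\sigma=n+\mu-1 .
\]
As $\mu$ is prime to $n$, we get $\mu=k^2$ and $n-2\mu=c^2$ with $(2c-3k)^2+3k^2=4$. So $\mu=1$ and $n\in\{3,6\}$. Applying \eqref{eq:integral} to $f_s$ gives $\frac p{3bn}+\frac19\in\ZZ$. Thus $n=3$, $b=1$ and $p\equiv8\pmod9$.

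Finally suppose that the string is covered, so $\ell=j=2$. Let $t$ be the odd part of $m=n$. Then $(m,b)$ is $(t,1)$, $(t,2)$ or $(2t,1)$. At the primes dividing $t$, the integrality of $\chi(-(e_1/m)B)$ gives
\[
t^2\mid p^2-3bmp-(m-2)b^2 .
\]
If $m\ge11$, this is (3). Otherwise $m\in\{2,3,6,9\}$, as $-2$ is a square modulo $t$. For $m=2,3,6$ every vertex other than $u$ has norm $2$, so none covers the string. For $m=9$ we have $p/b\equiv41$ or $67\pmod{81}$. The first case is (2) with $(a,k,c)=(1,2,1)$. In the second, the integrality of $\ip\kappa{(e_1/m)B}$ forces $q=5$. Then $L=6$ and every vertex other than $u$ has norm at most $3$, so again none covers the string.
\end{proof}

\section{Counting the remaining primes}\label{sec:sieve}

To prove Theorem~\ref{thmA}, we first show that the classes of Theorem~\ref{thmB} miss a subset of $\widehat\ZZ^\times$ of positive Haar measure, and then pass to primes. In this section $\tau$ is the divisor function. If $N$ is a product of pairwise coprime Markov numbers, then $\tau(N)\le2.4N^{1/4}$, as one checks at the primes $2$, $5$ and $13$.

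Consider case (2). An even $m$ forces $p\equiv1\pmod4$, so we may assume that $m$ is odd. Let $t$ be the largest divisor of $m$ prime to $c$. Then $p\equiv bc/k\pmod{t^2}$ and $(m/t)^2\mid c$. The pair $(k,c)$ belongs to two triples, with $a_1<a_2$, $a_1+a_2=3kc$ and $a_1a_2=k^2+c^2$. For $a=a_2$ we keep only the congruence modulo $a_2^2$. For $a=a_1$ we have $m>a_2$, and $m$ lies in a single class modulo $a_1k^2$. Since $a_2<9a_1k^2$, for fixed $(k,c,b)$ we obtain
\begin{equation}\label{eq:msum}
\sum t^{-7/4}\le14\,c^{7/8}a_2^{-7/4}.
\end{equation}

\begin{proposition}\label{prop:measure}
The complement in $\widehat\ZZ^\times$ of the classes of Theorem~\ref{thmB} has positive measure. If $t^2$ runs over the moduli of these classes, then $\sum t^{-7/4}$ converges.
\end{proposition}

\begin{proof}
Define $G=\prod_qG_q$ by removing the following classes, all of prime power modulus:
\begin{itemize}
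\item $1$ modulo $4$ and $8$ modulo $9$;
\item for $(k,c)=(1,1),(1,2),(2,1),(2,5)$ and $b\mid kc$, the class $bc/k$ modulo $q^2$ for each prime $q\ge5$ not dividing $c$, and modulo $3^2,3^4,3^4,3^8$ respectively;
\item for the triples with $\min(k,c)\le5$ and $a\in\{5,13,29,89,169,233,433\}$, the classes $bc/k$ modulo $a^2$.
\end{itemize}
The last list consists of all odd Markov numbers strictly between $1$ and $985$. The measure of $G_q$ is $1/2$ for $q=2$, at least $0.61$ for $q=3$, $13/20$ for $q=5$, and at least $3/4$ for $q\ge7$. It is at least $102/110$ for $q\ge11$ with $q\equiv1,3\pmod8$, and it is $1-O(q^{-2})$ in general. So $G$ has positive measure. A class modulo $t^2$ occupies a proportion of $G$ that is at most $2.5\,t^{-7/4}$ for odd $t$, and at most $8.5\,t^{-7/4}$ for even $t$. We now bound the total proportion occupied by the classes that can still meet $G$.

\textit{Case (2) with $a=1$ and $(k,c)=(5,2),(5,13),(13,5)$.} Here $t=c^2+jk^2$ and there are four values of $b$. Each pair contributes at most $\frac{40}3k^{-2}(k^2+c^2)^{-3/4}$. The total is less than $0.06$.

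\textit{Case (2) with $\min(k,c)\le5$ and $a\ge985$.} We use the modulus $a^2$. For each choice of $a$ and of $\min(k,c)$ there are four pairs $(k,c)$, and $kc<75a$. They contribute at most $71a^{-3/2}$. The values of $a$ form four sequences, which start at $985,1597,2897,6466$ and grow by factors of at least $2.5$. The total is less than $0.01$.

\textit{Case (2) with $\min(k,c)\ge13$.} Now $a_2\ge2.9kc$. By \eqref{eq:msum}, the two orderings of a pair together contribute at most $2.78(kc)^{-5/8}$. The pairs with $a_1\le5$ form four sequences, in which $kc$ starts at $442,2522,4901,12557$ and grows by factors of at least $6$. All other pairs arise from these by repeatedly passing from $\{k,c\}$ to $\{k,a_2\}$ or $\{c,a_2\}$, and each such step multiplies $kc$ by at least $37$. The total is at most
\[
2.78\cdot\frac{442^{-5/8}+2522^{-5/8}+4901^{-5/8}+12557^{-5/8}}{(1-6^{-5/8})(1-2\cdot37^{-5/8})}<0.2 .
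\]

\textit{Case (3).} By Hensel's lemma, for each $(m,b)$ the number of classes equals the number of square roots of $-2$ modulo $t$. With one pair $(m,b)$ for every odd $t\ge1$, the sum of the proportions is bounded by the Euler product
\[
\Big(1+\frac3{8\cdot0.61}\Big)\prod_{\substack{q\ge11\\ q\equiv1,3\ (8)}}\Big(1+\frac{1.08\cdot2q}{(q-1)(q^2-1)}\Big)<1.699 .
\]
For the estimate, the primes $q\ge41$ may be replaced by all integers in the same residue classes. The terms for $t=1,3,9$ add up to more than $1.607$, and the term for $t=9$ is less than $0.061$. There are three pairs $(m,b)$ for $t\ge11$ and one for $t=9$. The total is less than $3\cdot0.092+0.061<0.34$.

\textit{Case (4).} Put $h(w)=\tau(\lcm(2,w))w^{-7/4}$. Then $h(5)<0.24$ and $h(13)<0.045$. The sum of $h$ over all Markov numbers $w\ge29$ is less than $0.032$. Indeed, those beyond $34$ lie in the subtrees of the Markov tree that start at $89,169,194,433,1325$, and on each subtree $\sum w^{-3/2}$ is at most twice its first term.

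A residual class occupies a proportion at most $8.5(m/w)^{-7/4}$. For $a=1$ and $a=5$ this improves to $8.5m^{-7/4}$, because no $j\in\{2,6,21,31,46,56,71\}$ has a prime factor that is $1$ modulo $4$. For $a\ge5$ and given $w$ and $y$, there are at most $6\tau(\lcm(2,a))$ choices of $j$, of the sign and of $n$, and $m\ge aw^2y$. Since $6\cdot8.5\,\zeta(7/4)<101$, the classes with $a\ge13$ contribute at most
\[
101\sum_{13\le a<w}h(a)h(w)<101\big(0.045\cdot0.032+\tfrac12\,0.032^2\big)<0.2 .
\]
Those with $a=5$ contribute at most $101\,h(5)\sum_{w\ge13}h(w)w^{-7/4}<0.015$. Those with $a=1$ contribute at most $17(\zeta(7/4)-1)\sum_{w\ge5}h(w)(7w)^{-7/4}<0.01$. The total is less than $0.23$.

The five bounds add up to $0.84<1$, which proves the first claim. The convergence follows from the same estimates and from \eqref{eq:msum}, since $\sum k^{-3/2}c^{-5/8}$ converges over Markov pairs.
\end{proof}

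\begin{proof}[Proof of Theorem~\ref{thmA}]
Fix $t_0$. Only finitely many classes have $t\le t_0$. By the prime number theorem for arithmetic progressions, the primes that avoid them have density at least the measure in Proposition~\ref{prop:measure}. It remains to show that the other classes remove a set of primes whose upper density tends to $0$ as $t_0\to\infty$.

We count primes $p\le X$. For $t_0<t\le X^{1/4}$, the Brun--Titchmarsh inequality allows $O(X/(\varphi(t^2)\log X))$ primes in each class. This suffices, because $\sum t^{-7/4}$ converges. For $t>X^{1/4}$, each class contains at most $X/t^2+1$ integers up to $X$, and the terms $X/t^2$ add up to $O(X^{15/16})$. So it is enough to show that only $O(X^{0.9+\epsilon})$ classes arise from primes $p\le X$ in Theorem~\ref{thmB}.

Such a class has $bm\le X$. There are $O(\log^2X)$ Markov triples with entries at most $X$ \cite{Zag}. So in cases (2) and (3), each $m$ gives $O(X^\epsilon)$ classes, and we may assume $m\ge X^{0.9}$. Then $b\le X^{0.1}$.

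In case (2), fix the triple, $b$ and the divisor $m/t$ of $c$. If $k>X^{0.1}$ or $m/t>X^{0.2}$, there are $O(X^{0.8})$ values of $m$. Otherwise $|kp-bc|\le2X^{1.1}<t^2$ for large $X$, so $kp=bc$. This is impossible, since $b,c<p$.

For the last two cases we use the theorem of Bombieri and Pila \cite{BP}: an absolutely irreducible conic has $O(X^{1/2+\epsilon})$ integer points in a box of side $X$, uniformly in the conic. In case (3), the point $(p,t)$ lies on one of the conics
\[
p^2-3bmp-(m-2)b^2=it^2,\qquad i=O(X^{0.2}).
\]
Completing the square shows that each of these is absolutely irreducible or has at most one real point. So there are $O(X^{0.7+\epsilon})$ possibilities.

In case (4) there are $O(X^\epsilon)$ choices of $a,w,j,b$ and the sign. For each of them, eliminating $\sigma$ from \eqref{eq:cut} gives a conic in $(n,y)$. Its quadratic part has discriminant $9w^2-4$ up to a square factor, so the conic contains no rational line. Hence there are $O(X^{1/2+\epsilon})$ residual classes with $m\le X$.
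\end{proof}

\begin{thebibliography}{99}
\bibitem{Bad} L. B\u adescu, \textit{Normal projective degenerations of rational and ruled surfaces}, J. Reine Angew. Math. 367 (1986).
\bibitem{BPSS} M. Beke, H. Park, D. Shin and A. I. Stipsicz, \textit{Normal complex surface singularities with rational homology disk smoothings}, arXiv:2610.20991.
\bibitem{BP} E. Bombieri and J. Pila, \textit{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem{CU} M. Canedo and G. Urz\'ua, \textit{Degenerations of the complex projective plane with only rational singularities}, arXiv:2607.19348.
\bibitem{DS} K. DeVleming and D. Stapleton, \textit{Smooth limits of plane curves of prime degree and Markov numbers}, J. \'Ec. polytech. Math. 11 (2024), 683--731; arXiv:2208.10595.
\bibitem{Don} S. K. Donaldson, \textit{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).
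\bibitem{Elk} N. D. Elkies, \textit{A characterization of the $\ZZ^n$ lattice}, Math. Res. Lett. 2 (1995).
\bibitem{ES} J. D. Evans and I. Smith, \textit{Markov numbers and Lagrangian cell complexes in the complex projective plane}, Geom. Topol. 22 (2018).
\bibitem{GJ} J. Greene and S. Jabuka, \textit{The slice-ribbon conjecture for 3-stranded pretzel knots}, Amer. J. Math. 133 (2011).
\bibitem{GO} J. E. Greene and B. Owens, \textit{Alternating links, rational balls, and tilings}, preprint (2022).
\bibitem{GS} G.-M. Greuel and J. Steenbrink, \textit{On the topology of smoothable singularities}, Proc. Sympos. Pure Math. 40 (1983).
\bibitem{HP} P. Hacking and Y. Prokhorov, \textit{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).
\bibitem{KK} J. Koll\'ar and S. J. Kov\'acs, \textit{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).
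\bibitem{Lis} P. Lisca, \textit{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. 11 (2007).
\bibitem{Man} M. Manetti, \textit{Normal degenerations of the complex projective plane}, J. Reine Angew. Math. 419 (1991).
\bibitem{PS} H. Park and D. Shin, \textit{Positivity of Wahl defects and specialization of reflexive powers of the canonical sheaf}, arXiv:2610.21092.
\bibitem{SSW} A. I. Stipsicz, Z. Szab\'o and J. Wahl, \textit{Rational blowdowns and smoothings of surface singularities}, J. Topol. 1 (2008).
\bibitem{Zag} D. Zagier, \textit{On the number of Markoff numbers below a given bound}, Math. Comp. 39 (1982).
\end{thebibliography}

\end{document}
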